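\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{plain}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\newtheorem*{thmthree}{Theorem 3}
\newtheorem*{thmfour}{Theorem 4}
\newtheorem*{corone}{Corollary 1}
\newtheorem*{cortwo}{Corollary 2}

\newcommand{\R}{\mathbb R}
\newcommand{\Cx}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
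\newcommand{\bF}{\mathbf F}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ini}{\mathrm{in}}

\title{Infinitesimally transitive Lie pseudogroups are analytic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

A geometric structure is homogeneous when its symmetries carry any point to any other. If the symmetries depend on finitely many parameters, Lie theory tells us two things. First, the group is determined locally by its Lie algebra and an isotropy subalgebra. Second, the structure is real analytic in suitable coordinates, even if it was only known to be smooth. The second statement goes back to F.~Schur \cite{Schur}. Hilbert recalls it in his fifth problem, and goes on to ask about infinite groups \cite{Hilbert}.

For the infinite groups, that is, for Lie pseudogroups, the infinitesimal object is an algebra of formal vector fields. Cartan's theory \cite{Cartan,SS} shows that it determines a transitive pseudogroup, provided that everything is assumed analytic from the start. The assumption enters through the Cartan--K\"ahler theorem. It is still present in the modern treatments by Pfaffian groupoids \cite{Salazar,CY}: the correspondence with Spencer operators holds for smooth data, but local solutions are obtained only for analytic equations or in finite type. There is a reason for this. Guillemin and Sternberg \cite{GS2} used Lewy's equation to construct smooth structures that are formally equivalent and not equivalent.

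This leaves the basic question open. Suppose that a smooth equation really does define a transitive pseudogroup, with enough vector fields to move in every direction. Is the pseudogroup determined by its formal algebra, and is it analytic? We prove that both answers are yes, with no condition on the algebra.

We work with \emph{Lie equations} $A=(A_j\subset J^jTM)_{j\ge0}$. These are the towers of Lie algebroids that a smooth pseudogroup defines (see \S\ref{sec:lie}), and formal integrability is part of the definition. The solutions of $A$ are the infinitesimal transformations of the pseudogroup. We call $A$ \emph{formally transitive} if $A_0=TM$, and \emph{transitive at $x$} if its local solutions span $T_xM$. A subspace of $T_xM$ is \emph{non-characteristic} if no nonzero complex characteristic covector vanishes on it. The whole tangent space is always non-characteristic.

\begin{thmone}
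Let $A$ be a smooth, formally transitive Lie equation on $M$ and let $x\in M$. The following are equivalent:
\begin{enumerate}
\item $A$ is real analytic in some smooth chart around $x$;
\item for every $j$, every element of $A_{j,x}$ is the $j$-jet of a local solution;
\item $A$ is transitive at $x$;
\item the values at $x$ of the local solutions span a non-characteristic subspace.
\end{enumerate}
\end{thmone}

\begin{thmtwo}
Let $A$ and $A'$ be smooth, formally transitive Lie equations, transitive at $x$ and $x'$ respectively. Let $z$ be a formal diffeomorphism that carries the formal algebra of $A$ at $x$ onto that of $A'$ at $x'$. Then for every $l$ there is a smooth local diffeomorphism $\varphi$, with the same $l$-jet at $x$ as $z$, such that $\varphi_*A=A'$.
\end{thmtwo}

Together with Cartan's third fundamental theorem, this says that germs of smooth transitive Lie equations are classified by closed transitive algebras of formal vector fields. Theorem 1 also has a consequence that does not mention any differential equation.

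\begin{corone}
Let $X_1,\dots,X_n$ be any smooth frame on a connected manifold $M$. Every point has a smooth chart in which all the geometric structures on $M$ that are invariant under $X_1,\dots,X_n$ are real analytic.
\end{corone}

Here a geometric structure is a smooth section of a natural bundle, for instance a tensor field, a distribution, a connection or a differential operator. Nothing is assumed about the brackets of the $X_i$, and the $X_i$ themselves need not become analytic. As an example, a smooth CR structure whose infinitesimal automorphisms span the tangent space is analytic, hence locally embeddable \cite{AH}, whatever its dimension, codimension and Levi form.

Transitivity is always meant here in the infinitesimal sense. A pseudogroup has this property if it contains a smooth family $g_t$, with $g_0=\mathrm{id}$, for which $t\mapsto g_t(x)$ is a submersion. We do not decide whether it follows from the mere existence of elements joining any two points. All our conclusions about analyticity are local.

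\medskip
Let us place these results in the literature. The smooth equivalence problem has been solved for several classes of formal algebras: those of finite type, the elliptic ones (Malgrange \cite{Malgrange}), and the flat ones (Goldschmidt and Spencer \cite{GoS}, Buttin and Molino \cite{BM}; see also \cite{Molino}). Further counterexamples were given by Conn \cite{Conn}, and \cite{Gold3} is a survey. Those theorems restrict the algebra and assume no symmetries. Ours allow every algebra and assume symmetries, so they do not reprove the earlier ones. In CR geometry, embeddability in the presence of a transverse finite-dimensional group is due to Baouendi, Rothschild and Treves \cite{BRT}, and Zaitsev \cite{Zaitsev} compared the notions of homogeneity for manifolds already known to be analytic.

The proof draws on older ideas. Adding a gauge condition to an equivalence problem is Malgrange's method \cite{Malgrange}. The sum of the squares of a set of symmetries is Nelson's tool for producing analytic vectors \cite{Nelson}. Gaining a derivative by integration in a cone-shaped domain goes back to Nagumo \cite{Nagumo}, and reducing a system to its leading monomials by unequal rescalings is familiar from Grauert's division theorem \cite{Grauert}. What we add is a gauge condition built from the symmetries of both structures, and the fact that the resulting system can be solved without losing either derivatives or domain.

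\subsection*{Description of the sections}

\noindent\underline{\textbf{Section 1: preliminaries.}} We fix the language of towers of equations and recall the classical results that we use.

\medskip
\noindent\underline{\textbf{Section 2: constant coefficients.}} This is the linear picture. We couple a system with constant coefficients to a Laplacian. After a suitable rescaling of the coordinates, the coupled system can be solved on a cross-polytope with full gain of derivatives in H\"older spaces.

\medskip
\noindent\underline{\textbf{Section 3: the existence theorem.}} We prove a smooth counterpart of the Cartan--K\"ahler theorem (Theorem \ref{thm:exist}), in which second order symmetries take the place of analyticity.

\medskip
\noindent\underline{\textbf{Section 4: relative connections and Pfaffian groupoids.}} The first application is to the linear equations and the groupoids of \cite{Salazar}. No transitivity is needed here.

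\begin{thmthree}
Let $(\cF,\cD)$ be a smooth, formally integrable relative connection over $M$. Suppose that the vector fields underlying its infinitesimal symmetries span a non-characteristic subspace of $T_xM$. Then every element over $x$ of every prolongation $P^l_{\cD}(\cF)$ is the $l$-jet of a smooth local solution.
\end{thmthree}

\begin{cortwo}
Let $(\mathcal G,\mathcal H)$ be a smooth Pfaffian groupoid with connected source fibers, whose Spencer operator $\cD$ is formally integrable. Suppose that, at every point, the anchors of the local solutions of $\cD$ span a non-characteristic subspace. Then a smooth local solution of $(\mathcal G,\mathcal H)$ passes through every arrow.
\end{cortwo}

\noindent\underline{\textbf{Section 5: Lie equations.}} We prove Theorems 1 and 2 and Corollary 1. They rest on the following criterion for the integrability problem, valid for every transitive model.

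\begin{thmfour}
Let $A'$ be a formally transitive Lie equation which is transitive at $x'$. An almost $A'$-structure, modelled at $x$ on the point $x'$, is integrable if and only if its infinitesimal automorphisms span $T_xM$. It is enough that they span a non-characteristic subspace.
\end{thmfour}

\section{Preliminaries}

\subsection{Towers of equations}

Let $J^j=J^j(\R^n,\R^m)$, with coordinates $(x,u_\beta)$, $|\beta|\le j$, and total derivatives $D_1,\dots,D_n$. Fix an $\R^m$-valued formal power series $z$ at the origin, and write $z_j\in J^j$ for its $j$-jet. Let $\cO_j$ be the ring of germs of smooth functions at $z_j$, and let $\cO=\bigcup_j\cO_j$. Put $S=\R[\xi_1,\dots,\xi_n]$. The \textbf{linearization} and the \textbf{symbol} of $F\in\cO_j$ are
\[
\ell_F(v)=\sum_{|\beta|\le j}\frac{\partial F}{\partial u_\beta}\,D^\beta v,
\qquad
\sigma_j(F)=\sum_{|\beta|=j}\frac{\partial F}{\partial u_\beta}(z_j)\,\xi^\beta\in S^m .
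\]
Symbols are row vectors, and $\sigma_{j+1}(D_iF)=\xi_i\sigma_j(F)$.

\begin{definition}
A \textbf{tower of equations} through $z$ is a sequence of germs of submanifolds $R_j\subset J^j$ at $z_j$, with vanishing ideals $\cI_j\subset\cO_j$, such that:
\begin{itemize}
\item the projections $R_0\to\R^n$ and $R_{j+1}\to R_j$ are submersions;
\item $D_i\cI_j\subset\cI_{j+1}$ for all $i,j$. Equivalently, if $j^{j+1}_xu\in R_{j+1}$, then $j^ju$ is tangent to $R_j$ at $x$.
\end{itemize}
We say that $z$ is \textbf{realizable} if, for every $l$, there is a smooth germ $u$ with $j^l_0u=z_l$ such that $j^lu$ takes values in $R_l$.
\end{definition}

The prolongations of a formally integrable equation, together with its projections to lower orders when these are regular, form a tower through each formal solution. Put $\cI=\bigcup_j\cI_j$. Since the projections are submersions, $\cI\cap\cO_j=\cI_j$. The spaces $N_j=\sigma_j(\cI_j)$ form a graded submodule $N\subset S^m$, the \textbf{symbol module}. As $S$ is Noetherian, we can choose finitely many $E_a\in\cI_{k_a}$ whose symbols $p_a=\sigma_{k_a}(E_a)$ generate $N$. We give $D^\beta E_a$ the order $k_a+|\beta|$.

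\begin{lemma}\label{lem:ideal}
Choose, among the $D^\beta E_a$, functions $F_\nu$, of orders $k_\nu$, whose symbols form a basis of the vector space $N$.
\begin{enumerate}
\item The $F_\nu$ with $k_\nu\le j$ have independent differentials at $z_j$ and generate $\cI_j$.
\item If $F\in\cI_j$ and $\sigma_j(F)=0$, then
\[
F=\sum_{k_a+|\beta|\le j}c_{a\beta}\,D^\beta E_a,\qquad c_{a\beta}\in\cO_j,
\]
with $c_{a\beta}(z_j)=0$ whenever $k_a+|\beta|=j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $R_{-1}=\R^n$. The space $N_j$ is the annihilator of the kernel of $T_{z_j}R_j\to T_{z_{j-1}}R_{j-1}$. Hence $R_j$ has codimension $\sum_{i\le j}\dim N_i$, which is the number of $F_\nu$ with $k_\nu\le j$. Their differentials are independent because their symbols are. By Hadamard's lemma they generate $\cI_j$.

For the second part write $F=\sum_{k_\nu\le j} c_\nu F_\nu$. The $F_\nu$ vanish at $z_j$, so $0=\sigma_j(F)=\sum_{k_\nu=j}c_\nu(z_j)\sigma_j(F_\nu)$. Thus these $c_\nu(z_j)$ vanish.
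\end{proof}

\begin{definition}
A nonzero covector $\zeta\in\Cx^n$ is \textbf{characteristic} if the vectors $p(\zeta)$, $p\in N$, do not span $\Cx^m$. A subspace of $T_0\R^n$ is \textbf{non-characteristic} if no characteristic covector vanishes on it.
\end{definition}

By the Nullstellensatz, the span of $\partial_1,\dots,\partial_d$ is non-characteristic exactly when
\begin{equation}\label{eq:nonchar}
\dim_\R\ S^m/\big(N+(\xi_1,\dots,\xi_d)S^m\big)<\infty .
\end{equation}

A \textbf{linear tower} on a vector bundle $\cF$ is a sequence of vector subbundles $R_j\subset J^j\cF$ such that $R_{j+1}\to R_j$ is onto and $R_{j+1}\subset J^1R_j$. Each of its elements is the jet of a formal solution $z$, and its germ at $z$ is a tower of equations. The symbol module then depends only on the base point.

\subsection{Lie equations}\label{sec:lie}

\begin{definition}
A \textbf{Lie equation} on $M$ is a linear tower $A=(A_j)$ on $TM$ in which every $A_j$ is a Lie subalgebroid of $J^jTM$. A \textbf{solution} is a local vector field $X$ with $j^jX\in A_j$ for all $j$. The \textbf{formal algebra} at $x$ is $L_x=\varprojlim A_{j,x}$. We say that $A$ is \textbf{analytic} in a chart if all the $A_j$ are analytic subbundles there.
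\end{definition}

If $\Gamma$ is a smooth pseudogroup in the sense of \cite[\S1.2.4]{Salazar}, the Lie algebroids of its jet groupoids form a Lie equation. Its solutions are the vector fields whose flows lie in $\Gamma$.

An invertible $(j+1)$-jet $p=j^{j+1}_x\varphi$ acts on $j$-jets of vector fields by $p_*(j^j_xX)=j^j_{\varphi(x)}(\varphi_*X)$. We use three standard facts.

\begin{description}
\item[(L1)] Locally there is a $k$ such that $A_{j+1}$ is the prolongation of $A_j$ for all $j\ge k$. This is the stabilization of towers of tableaux \cite[\S1.1.6]{Salazar}.

\item[(L2)] If $j_x^{j+1}X$ and $j_x^{j+1}Y$ lie in $A_{j+1}$, then $j^j_x[X,Y]\in A_j$. Indeed, $j^jX$ and $j^jY$ agree to first order at $x$ with sections of $A_j$.

\item[(L3)] The flows of sections of $A_{j+1}$, which are bisections of the groupoid of invertible $(j+1)$-jets, preserve $A_j$. Indeed, the action above differentiates to
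\[
\mathrm{ad}_a\,b=[\pr\,a,b]+D^{\rm clas}_{\rho(b)}a ,
\]
where $\rho$ is the anchor and $D^{\rm clas}$ is the classical Spencer operator \cite[\S1.3.2]{Salazar}. Both terms are sections of $A_j$ when $a\in\Gamma(A_{j+1})$ and $b\in\Gamma(A_j)$.
\end{description}

We also need the classical analytic theory.

\begin{theorem}\label{thm:classical}
\begin{enumerate}
\item \textup{(Cartan--K\"ahler; \cite{Gold1}.)} If $A$ is analytic, then every element of $A_j$ is the $j$-jet of an analytic solution.
\item \textup{(Cartan's third fundamental theorem; \cite{Gold2,NR}, with the realization theorem of \cite{GS1}.)} Let $L$ be a closed transitive Lie algebra of formal vector fields at $0\in\R^n$. There are an analytic, formally transitive Lie equation near $0$ and a formal diffeomorphism that carries $L$ onto its formal algebra at $0$.
\end{enumerate}
\end{theorem}

\section{Constant coefficients}

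\subsection{Statement}

We add one variable $x_0$ and put $\hat S=\R[\xi_0,\dots,\xi_n]$. Fix $0<\alpha<1$, and let
\[
\Omega=\{y\in\R^{n+1}:\ |y_0|+\dots+|y_n|<1\}
\]
be the cross-polytope. For an integer $r$, define a graded $\hat S$-module $\cC^r$ as follows. Its part of degree $k$ is $C^{r-k,\alpha}(\overline\Omega)$ for $k\le r$, and zero for $k>r$. The variable $\xi_i$ acts as $\partial_i$ in degrees $k<r$, and as zero otherwise. For a finitely generated graded $\hat S$-module $\cK$ we write
\[
e^q_r(\cK)=\mathrm{Ext}^q_{\hat S}(\cK,\cC^r)_0
\]
for the part of degree zero. A graded free resolution of $\cK$ is a sequence of matrices of homogeneous polynomials. Replacing $\xi$ by $\partial$ gives a complex of bounded operators between H\"older spaces, and $e^q_r(\cK)$ is its cohomology. Shifting degrees gives $e^q_r(\cK(-k))=e^q_{r-k}(\cK)$.

Fix $0\le d\le n$. For a graded submodule $N\subset S^m$ put
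\[
\Delta=\xi_0^2+\xi_1^2+\dots+\xi_d^2,\qquad
\cK(N)=\hat S^m/(\hat SN+\Delta\hat S^m).
\]
For $\lambda\in(0,\infty)^n$, let $N^\lambda$ be the image of $N$ under the substitution $\xi_i\mapsto\lambda_i\xi_i$.

\begin{proposition}\label{prop:const}
Suppose that $N$ satisfies \eqref{eq:nonchar}. There is an $r_0$ such that, for every $r\ge r_0$, one can choose $\lambda$ with
\[
e^1_r(\cK(N^\lambda))=e^2_r(\cK(N^\lambda))=0 .
\]
\end{proposition}

We prove this first for monomial modules and then pass to $N^\lambda$ by perturbation.

\subsection{An iteration lemma}

\begin{definition}
A pair of bounded operators $\cU\xrightarrow{P}\cV\xrightarrow{Q}\cW$ between Banach spaces is \textbf{$C$-exact} if for every $v\in\cV$ there is $h\in\cU$ with
\[
\|h\|\le C\|v\|,\qquad \|v-Ph\|\le C\|Qv\| .
\]
\end{definition}

If $\ker Q=\operatorname{im}P$ and $Q$ has closed range, then the pair is $C$-exact for some $C$. To see this, use the open mapping theorem to choose $v'$ with $Qv'=Qv$ and $\|v'\|\le C'\|Qv\|$, and then again to solve $Ph=v-v'$ with a bound. In particular, a complex of Banach spaces that is exact in degrees $q$ and $q+1$ is $C$-exact in degree $q$.

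\begin{lemma}\label{lem:iter}
Let $(P,Q)$ be $C$-exact and let $\eta=1/(4C)$. Let $\Phi$ be a map from the closed unit ball of $\cU$ to $\cV$ such that $\|\Phi(0)\|\le 1/(2C)$ and, for all $w,w'$ in the ball,
\[
\|\Phi(w')-\Phi(w)-P(w'-w)\|\le\eta\|w'-w\|,\qquad \|Q\Phi(w)\|\le\eta\|\Phi(w)\| .
\]
Then $\Phi$ has a zero.
\end{lemma}

\begin{proof}
Put $w_0=0$ and $w_{i+1}=w_i-h_i$, where $h_i$ is given by $C$-exactness for $v=\Phi(w_i)$. Then
\[
\|\Phi(w_{i+1})\|\le\|\Phi(w_i)-Ph_i\|+\eta\|h_i\|\le 2C\eta\,\|\Phi(w_i)\|=\tfrac12\|\Phi(w_i)\| .
\]
By induction $\|h_i\|\le C2^{-i}\|\Phi(0)\|\le2^{-i-1}$. So the $w_i$ stay in the ball and converge. The map $\Phi$ is Lipschitz, so the limit is a zero.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $(P,Q)$ be $C$-exact. If $Q'P'=0$ and $\|P'-P\|,\|Q'-Q\|\le1/(4C)$, then $\ker Q'=\operatorname{im}P'$.
\end{lemma}

\begin{proof}
For small $v\in\ker Q'$, apply Lemma \ref{lem:iter} to $\Phi(w)=P'w-v$. Here $Q\Phi=(Q-Q')\Phi$.
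\end{proof}

\subsection{Harmonic functions on the cross-polytope}

In this subsection $\Omega_b$ is the cross-polytope in $\R^b$, and $\nabla^2$ is the Euclidean Laplacian. For $r\ge0$ the map
\begin{equation}\label{eq:poisson}
\nabla^2:C^{r+2,\alpha}(\overline\Omega_b)\longrightarrow C^{r,\alpha}(\overline\Omega_b)\quad\text{is onto.}
\end{equation}
Indeed, the right-hand side extends to a compactly supported function of class $C^{r,\alpha}$, and we take its Newtonian potential.

The next lemma is where the shape of the domain matters. Every face is transverse to every coordinate direction, so integrating in one variable gains a derivative in all of them.

\begin{lemma}\label{lem:harm}
Let $b\ge2$ and $r\ge2$. For every harmonic $h\in C^{r,\alpha}(\overline\Omega_b)$ there is a harmonic $v\in C^{r+1,\alpha}(\overline\Omega_b)$ with $\partial_bv=h$.
\end{lemma}

\begin{proof}
Write $y=(y',y_b)$. The function $\delta(y)=1-\sum|y_i|$ is comparable to the distance to the boundary. For $|\gamma|=r$, apply the interior estimates for harmonic functions to $\partial^\gamma h-\partial^\gamma h(y)$, on a ball about $y$ of radius comparable to $\delta(y)$. This gives
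\[
|\partial^\beta h(y)|\le C\,\delta(y)^{\alpha-i}\qquad\text{for }|\beta|=r+i,\ i=1,2 .
\]
Put $v_1(y)=\int_0^{y_b}h(y',t)\,dt$. A derivative of $v_1$ of order $r+2$ that contains $\partial_b$ is a derivative of $h$ of order $r+1$. One that does not contain $\partial_b$ is bounded by
\[
C\int_0^{|y_b|}\big(\delta(y',0)-t\big)^{\alpha-2}\,dt\le\frac{C}{1-\alpha}\,\delta(y)^{\alpha-1}.
\]
So each derivative $f$ of $v_1$ of order $r+1$ satisfies $|df|\le C\delta^{\alpha-1}$.

It follows that $f$ is $\alpha$-H\"older. Given $y,\tilde y$ at distance $\tau\le\frac12$, join them by the broken line through $(1-\tau)y$ and $(1-\tau)\tilde y$. We have $\delta((1-t)y)\ge t$, and $\delta\ge\tau$ on the middle segment. So each of the three segments contributes at most $C\tau^\alpha$. Hence $v_1\in C^{r+1,\alpha}(\overline\Omega_b)$.

Since $h$ is harmonic, $\nabla^2v_1=\partial_bh(y',0)$, and this function lies in $C^{r-1,\alpha}(\overline\Omega_{b-1})$. By \eqref{eq:poisson} it equals $\nabla^2v_2$ for some $v_2(y')\in C^{r+1,\alpha}(\overline\Omega_{b-1})$. Take $v=v_1-v_2$.
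\end{proof}

For $I\subset\{1,\dots,n\}$ put
\[
\cK_I=\hat S\big/\big(\xi_0^2+\dots+\xi_n^2,\ \xi_i\ (i\in I)\big).
\]

\begin{lemma}\label{lem:coord}
We have $e^q_r(\cK_I)=0$ for $q\ge1$ and $r\ge|I|+2$.
\end{lemma}

\begin{proof}
We use induction on $|I|$. For $I=\emptyset$ the statement is \eqref{eq:poisson}. Let $j\in\{1,\dots,n\}\setminus I$, $I'=I\cup\{j\}$ and $r\ge|I|+3$. The module $\cK_I$ is free over $\R[\xi_j]$, so there is an exact sequence
\[
0\longrightarrow\cK_I(-1)\xrightarrow{\ \xi_j\ }\cK_I\longrightarrow\cK_{I'}\longrightarrow0 .
\]
By the long exact sequence and the induction hypothesis, $e^q_r(\cK_{I'})=0$ for $q\ge2$, and $e^1_r(\cK_{I'})$ is the cokernel of
\[
\partial_j:e^0_r(\cK_I)\longrightarrow e^0_{r-1}(\cK_I).
\]
These are the spaces of harmonic functions, of classes $C^{r,\alpha}$ and $C^{r-1,\alpha}$, that do not depend on the $y_i$ with $i\in I$. Such functions are harmonic functions on the cross-polytope in the remaining variables, which include $y_0$ and $y_j$. By Lemma \ref{lem:harm} the map is onto.
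\end{proof}

\subsection{Proof of Proposition \ref{prop:const}}

\emph{The initial module.} Order the monomials $\xi^\beta e_b$ of $S^m$ first by total degree, then by their degree in $\xi_{d+1},\dots,\xi_n$, then lexicographically in $\beta$, and finally by $b$. Let $N^0=\ini(N)$ be the initial module.

By \eqref{eq:nonchar}, for $i>d$, all $b$ and large $T$, the module $N$ contains a homogeneous element $\xi_i^Te_b-h$ with $h\in(\xi_1,\dots,\xi_d)S^m$. Its initial term is $\xi_i^Te_b$. Thus $S^m/N^0$ is killed by a power of each $\xi_i$ with $i>d$. Being a sum of quotients of $S$ by monomial ideals, it has a finite filtration whose factors are shifts of modules $S/(\xi_i:i\in I)$. Each set $I$ that occurs contains $\{d+1,\dots,n\}$.

The functor $\cM\mapsto\cM[\xi_0]/\Delta\,\cM[\xi_0]$ is exact, because $\Delta$ is monic in $\xi_0$. It sends $S/(\xi_i:i\in I)$ to $\cK_I$ when $I\supset\{d+1,\dots,n\}$. So $\cK(N^0)$ has a finite filtration by shifts of the $\cK_I$. By Lemma \ref{lem:coord} there is an $r_0$ such that
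\begin{equation}\label{eq:mono}
e^q_r(\cK(N^0))=0\qquad\text{for all }q\ge1,\ r\ge r_0 .
\end{equation}

\emph{The degeneration.} We use the standard flat family \cite[\S15.8]{Eisenbud}. Let $(g_\mu)$ be a finite homogeneous Gr\"obner basis of $N$. Give $e_b$ the weight $b$. Give $\xi_i$ the weight $w_i=T^{n+1-i}$ for $i\le d$, and $w_i=T^{n+1}+T^{n+1-i}$ for $i>d$. If $T$ is a large integer, the initial term of each $g_\mu$ has larger weight than its other terms. Call this weight $\omega_\mu$, and put
\[
g_\mu^t=t^{\omega_\mu}\,g_\mu(t^{-w_i}\xi_i,\ t^{-b}e_b)\in S[t]^m .
\]
At $t=0$ these elements generate $N^0$. At a value $t>0$ they generate $N^\lambda$ with $\lambda_i=t^{-w_i}$, up to a rescaling of the basis $e_b$.

The quotient $\cM$ of $S[t]^m$ by the $g^t_\mu$ is free over $\R[t]$, with basis the monomials outside $N^0$. These monomials span by the division algorithm. They are independent because they are independent at each $t>0$. Hence $\cK=\cM[\xi_0]/\Delta\,\cM[\xi_0]$ is also free over $\R[t]$.

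Choose a graded resolution of $\cK$ by finitely generated free $\hat S[t]$-modules, with $t$ of degree zero. It splits over $\R[t]$, so it remains a resolution when we give $t$ a real value. For fixed $r\ge r_0$ we obtain complexes on fixed Banach spaces, whose differentials are polynomial in $t$. They compute $e^\bullet_r(\cK(N^0))$ at $t=0$ and $e^\bullet_r(\cK(N^\lambda))$ at $t>0$.

By \eqref{eq:mono}, the complex at $t=0$ is $C$-exact in degrees $1$ and $2$, for some $C$. By Lemma \ref{lem:stable}, the complex at a small $t>0$ is exact in these degrees. \qed

\section{The existence theorem}

\subsection{Definitions and statement}

Let $R$ be a tower of equations through $z$.

\begin{definition}
\mbox{}
\begin{itemize}
\item A \textbf{second order symmetry} of $R$ is an element $G\in\cO_2^m$ such that $\ell_F(G)\in\cI$ for all $F\in\cI$. Its symbol $\sigma_2(G)$ is an $m\times m$ matrix of quadratic forms.
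\item A \textbf{spray} for $R$ is an expression $B(v)=\sum_{i=1}^n b_i(v,D_iv)$, where the $b_i$ are bilinear maps $\R^m\times\R^m\to\R^m$ with coefficients in $\cO_1$, with the following property. For every $j$ and every $F\in\cI_j$,
\begin{equation}\label{eq:spray}
\sum_{\beta,\gamma}\frac{\partial^2F}{\partial u_\beta\,\partial u_\gamma}(v_\beta,v_\gamma)+\ell_F(B(v))=0
\end{equation}
whenever $(v_\beta)_{|\beta|\le j+1}$ is tangent at $(x,u_\beta)$ to a fiber of $R_{j+1}\to\R^n$.
\end{itemize}
\end{definition}

Equation \eqref{eq:spray} says that $u+sv+\frac12s^2B(v)$ satisfies $F=0$ to second order in $s$. For a linear tower, $B=0$ is a spray.

\begin{theorem}\label{thm:exist}
Suppose that $R$ has a spray, and second order symmetries $G_1,\dots,G_d$ with $\sigma_2(G_i)=\xi_i^2\cdot\mathrm{Id}$. If the span of $\partial_1,\dots,\partial_d$ is non-characteristic, then $z$ is realizable.
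\end{theorem}

\subsection{The idea of the proof}

This subsection is motivation only. Let $T$ and $T'$ be tensors, invariant under frames $(X_i)$ and $(Z_i)$ respectively. We look for $\varphi$ with $\varphi_*T=T'$, and we impose in addition
\[
\sum_i\,[Z_i,\varphi_*X_i]=0 .
\]
This condition says that $\sum_i L_{Z_i}L_{\varphi_*X_i}=\sum_i L_{\varphi_*X_i}L_{Z_i}$. The first operator kills $\varphi_*T$ and the second kills $T'$. So the error $\varphi_*T-T'$ satisfies a linear equation of Laplace type, and this is the compatibility condition of the enlarged system. The enlarged system is elliptic even if the original one is not.

We remain free to rescale the $X_i$ and $Z_i$. By Proposition \ref{prop:const}, a good rescaling makes the linearized system solvable without loss, and then a simple iteration converges. We also add a parameter $s$, to make the Laplacian injective on the symbol. The spray is what makes this parameter compatible with the equation.

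\subsection{Proof of Theorem \ref{thm:exist}}

Fix $l$. Keep the notation $E_a,k_a,p_a,F_\nu$ of Lemma \ref{lem:ideal}. Choose homogeneous generators $q_c=(q_{ca})$ of the module of relations $\sum_aq_{ca}p_a=0$, and write $l_c=\deg q_{ca}+k_a$. Let $K$ be the largest of $2$ and the $k_a$. Fix an integer $r$ at least as large as $l$, $r_0$, $2K$ and all the $l_c$.

Take $\lambda$ from Proposition \ref{prop:const}. Use $\lambda_ix_i$ as new coordinates and divide $G_i$ by $\lambda_i^2$. This preserves the hypotheses and all the degrees. So we may assume
\begin{equation}\label{eq:good}
e^1_r(\cK(N))=e^2_r(\cK(N))=0 .
\end{equation}
We now consider functions $u(s,x)$ of $n+1$ variables, with $s=x_0$, and put
\[
G=u_{ss}-B(u_s)+G_1+\dots+G_d .
\]
We shall solve $E_a=0$ and $G=0$ together. Functions in $\cO$ involve only derivatives with respect to $x_1,\dots,x_n$.

\subsubsection{The formal solution}

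\begin{lemma}\label{lem:formal}
For each $F\in\cI$ there is a finite identity
\begin{equation}\label{eq:evol}
D_0^2F-\ell_F(G)=\sum_\nu\big(c_\nu F_\nu+c'_\nu\,D_0F_\nu\big),
\end{equation}
where $c_\nu,c'_\nu$ are polynomials in the $D^\beta u_s$ with coefficients in $\cO$. Moreover, there is a formal power series $\hat z(s,x)$ with $\hat z(0,x)=z(x)$ and $\hat z_s(0,x)=0$, such that $G(\hat z)=0$ and $F(\hat z)=0$ for all $F\in\cI$.
\end{lemma}

\begin{proof}
Let $F\in\cI_j$. By the chain rule, $D_0^2F-\ell_F(G)$ is the left side of \eqref{eq:spray} with $v=u_s$, minus $\sum_i\ell_F(G_i)$. The last sum lies in $\cI$.

The left side of \eqref{eq:spray} is a quadratic form in $(v_\beta)_{|\beta|\le j+1}$. It vanishes where $F_\nu=0$ and $\ell_{F_\nu}(v)=0$ for all $k_\nu\le j+1$. These linear forms $\ell_{F_\nu}$ are independent at $z$, so we can complete them to linear coordinates in $v$ with coefficients in $\cO_{j+1}$. In these coordinates, a monomial that contains no $\ell_{F_\nu}$ has its coefficient in $\cI_{j+1}$. Since $\ell_{F_\nu}(u_s)=D_0F_\nu$, we obtain \eqref{eq:evol}.

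The equation $G=0$ expresses $u_{ss}$ through terms with at most one $s$-derivative. So it has a unique formal solution $\hat z$ with the given initial data. For $F\in\cI$ we have $F(z)=0$ as a formal series, because all the $D^\beta F$ vanish at $z$. Also $\partial_sF(\hat z)=\ell_F(\hat z_s)$ vanishes at $s=0$. Thus every $F(\hat z)$ is divisible by $s^2$.

Suppose that they are all divisible by $s^i$, with $i\ge2$. By \eqref{eq:evol}, every $\partial_s^2F(\hat z)$ is divisible by $s^{i-1}$. Hence every $F(\hat z)$ is divisible by $s^{i+1}$. By induction they all vanish.
\end{proof}

\subsubsection{The compatibility identities}

Let $\hat\cO_j$ be the ring of germs at $\hat z_j$ on $J^j(\R^{n+1},\R^m)$. The functions $D_0^iF_\nu$ vanish at $\hat z$, and their symbols $\xi_0^i\sigma(F_\nu)$ form a basis of $\hat SN$. So those with $i+k_\nu\le j$ cut out a submanifold $\hat R_j$, and the projections between the $\hat R_j$ are submersions. Their ideals $\hat\cI_j$ are stable under total derivatives, since $D_kD_0^iF_\nu=D_0^iD_kF_\nu$ and $D_kF_\nu\in\cI_{k_\nu+1}$ for $k\ge1$. Thus $\hat R$ is a tower of equations through $\hat z$. Its symbol module is generated by the symbols $p_a$ of the $E_a$, so Lemma \ref{lem:ideal} applies to it with the same $E_a$.

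Since $\hat z_s(0)=0$, the term $B(u_s)$ does not contribute to the symbol of $G$. Therefore $\sigma_2(G)=\Delta\cdot\mathrm{Id}$.

Let $\bF=(\bF_a)$ be the list of the $E_a$ followed by the $m$ components of $G$. We put $k_a=2$ for the new entries. The symbols of the $\bF_a$ are the rows of a matrix $\bP$ that presents $\cK(N)$. Let $\bQ$ be the matrix with rows
\[
(q_c,\,0)\qquad\text{and}\qquad(\Delta e_a,\,-p_a).
\]
These rows generate the relations among the rows of $\bP$. Indeed, suppose that $\sum f_ap_a+\Delta g=0$. Multiplication by $\Delta$ is injective on $\hat S^m/\hat SN$, so $g=\sum h_ap_a$ for some $h_a$. Adding $\sum h_a(\Delta e_a,-p_a)$ to $(f,g)$ leaves a relation among the $p_a$ alone, and this is a combination of the $q_c$.

From now on $c$ indexes all the rows of $\bQ$. The new rows have degrees $l_c=k_a+2\le r$.

\begin{lemma}\label{lem:bianchi}
For each row $c$ there are $\kappa_{ca\beta}\in\hat\cO_{l_c}$ such that
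\begin{equation}\label{eq:bianchi}
\sum_a\bQ_{ca}(D)\,\bF_a=\sum_{k_a+|\beta|\le l_c}\kappa_{ca\beta}\,D^\beta\bF_a ,
\end{equation}
with $\kappa_{ca\beta}(\hat z)=0$ whenever $k_a+|\beta|=l_c$.
\end{lemma}

\begin{proof}
For a row $(q_c,0)$, the left side lies in $\hat\cI_{l_c}$ and has zero symbol. Lemma \ref{lem:ideal} gives the result.

For a row $(\Delta e_a,-p_a)$, write the left side as
\[
\big[\Delta(D)E_a-\ell_{E_a}(G)\big]+\big[\ell_{E_a}(G)-p_a(D)G\big].
\]
The first bracket has order $k_a+2$, and it lies in $\hat\cI$ by \eqref{eq:evol}. Its symbol is $\Delta p_a-p_a\Delta=0$, so Lemma \ref{lem:ideal} applies again. The second bracket is a combination of the $D^\beta G$ with $|\beta|\le k_a$. By the definition of $p_a$, its coefficients with $|\beta|=k_a$ vanish at $\hat z$.
\end{proof}

\subsubsection{Rescaling}

Let $C^{k,\alpha}_*$ be the space of functions in $C^{k,\alpha}(\overline\Omega)$ whose $k$-jet at the origin is zero. Put
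\[
\cU=(C_*^{r,\alpha})^m,\qquad \cV=\bigoplus_aC_*^{r-k_a,\alpha},\qquad \cW=\bigoplus_cC_*^{r-l_c,\alpha}.
\]
Taking Taylor polynomials commutes with derivatives, so the spaces $C_*^{r-k,\alpha}$ form a direct summand of the module $\cC^r$. Hence \eqref{eq:good} holds for this summand too. Therefore the pair
\[
\cU\xrightarrow{\ \bP(\partial)\ }\cV\xrightarrow{\ \bQ(\partial)\ }\cW
\]
is $C$-exact for some $C$.

By Borel's lemma there is a smooth function $u^0$ with Taylor series $\hat z$. For small $\eps>0$, and for $w\in\cU$ with $\|w\|\le1$, define a function on $\eps\overline\Omega$ by
\[
u^w(\eps y)=u^0(\eps y)+\eps^{r+1}w(y).
\]
Then $(\partial^\beta u^w)(\eps y)=(\partial^\beta u^0)(\eps y)+\eps^{r+1-|\beta|}\partial^\beta w(y)$. So, for $j\le r$ and any $\kappa\in\hat\cO_j$,
\begin{equation}\label{eq:conv}
\kappa(j^ju^w)(\eps\,\cdot)\longrightarrow\kappa(\hat z)\quad\text{in }C^{r-j,\alpha}(\overline\Omega)\text{ as }\eps\to0,\text{ uniformly in }w.
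\end{equation}
Define
\[
\Phi_\eps(w)_a(y)=\eps^{k_a-r-1}\,\bF_a(j^{k_a}u^w)(\eps y).
\]
Since $u^w$ has the $r$-jet $\hat z_r$ at the origin, $\Phi_\eps(w)$ lies in $\cV$. We check the three hypotheses of Lemma \ref{lem:iter}.

First, $\bF_a(j^{k_a}u^0)$ is flat at the origin by Lemma \ref{lem:formal}. Hence $\|\Phi_\eps(0)\|\to0$.

Second,
\[
\Phi_\eps(w')_a-\Phi_\eps(w)_a=\sum_{|\beta|\le k_a}\eps^{k_a-|\beta|}
\Big(\int_0^1\frac{\partial\bF_a}{\partial u_\beta}\big(j^{k_a}u^{w+t(w'-w)}\big)(\eps\,\cdot)\,dt\Big)\,\partial^\beta(w'-w).
\]
By \eqref{eq:conv}, the right side differs from $\bP_a(\partial)(w'-w)$ by a term of norm $o(1)\|w'-w\|$.

Third, evaluate \eqref{eq:bianchi} on $u^w$ and multiply by $\eps^{l_c-r-1}$. This gives
\[
\sum_a\bQ_{ca}(\partial)\,\Phi_\eps(w)_a=\sum_{k_a+|\beta|\le l_c}\eps^{l_c-k_a-|\beta|}\,\kappa_{ca\beta}(j^{l_c}u^w)(\eps\,\cdot)\;\partial^\beta\Phi_\eps(w)_a .
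\]
By \eqref{eq:conv} and Lemma \ref{lem:bianchi}, every coefficient on the right tends to zero in $C^{r-l_c,\alpha}$. Thus $\|\bQ(\partial)\Phi_\eps(w)\|\le o(1)\|\Phi_\eps(w)\|$.

These estimates are uniform in $w$ and $w'$. So for small $\eps$, Lemma \ref{lem:iter} gives a zero $w$ of $\Phi_\eps$. The function $u=u^w$ is of class $C^{r,\alpha}$, has the $r$-jet $\hat z_r$ at the origin, and solves $\bF=0$.

\subsubsection{Regularity}

For real $\xi\ne0$ the matrix $\bP(\xi)$ is injective. If $(\xi_0,\dots,\xi_d)\ne0$, this holds because $\Delta(\xi)\ne0$. Otherwise $(\xi_1,\dots,\xi_n)$ is a nonzero covector that vanishes on $\partial_1,\dots,\partial_d$. It is not characteristic, so the $p_a(\xi)$ span.

The function $u$ satisfies the determined system of order $2K$
\[
\sum_a\,(D_0^2+\dots+D_n^2)^{K-k_a}\,\bP_a(D)^{\mathsf T}\,\bF_a=0 .
\]
Its symbol at $\hat z$ is $\sum_a|\xi|^{2(K-k_a)}\bP_a(\xi)^{\mathsf T}\bP_a(\xi)$, which is positive definite for real $\xi\neq0$. A solution of class $C^{2K,\alpha}$ of a smooth nonlinear elliptic system of order $2K$ is smooth \cite{DN}. Hence $u$ is smooth near the origin.

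\begin{proof}[End of the proof of Theorem \ref{thm:exist}]
The smooth germ $u(0,\cdot)$ has the $l$-jet $z_l$. It satisfies $E_a=0$, and therefore $D^\beta E_a=0$ for all $\beta$. By Lemma \ref{lem:ideal} its $l$-jet takes values in $R_l$.
\end{proof}

\section{Relative connections and Pfaffian groupoids}

\subsection{Linear equations; Theorem 3}

A derivation of a vector bundle $\cF$ is an operator $Y$ on sections such that $Y(fu)=fYu+X(f)u$ for some vector field $X$. It generates a local flow $\psi_t$ of bundle automorphisms, which covers the flow of $X$. We call a locally defined derivation an \textbf{infinitesimal symmetry} of a linear tower if its flow preserves every $R_j$.

\begin{proposition}\label{prop:linear}
Let $R$ be a linear tower. Suppose that the vector fields underlying its infinitesimal symmetries span a non-characteristic subspace of $T_xM$. Then every formal solution at $x$ is realizable.
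\end{proposition}

\begin{proof}
Choose symmetries $Y_1,\dots,Y_d$ and coordinates centred at $x$, such that $X_i(x)=\partial_i$ and these vectors span the subspace.

Let $Y$ be a symmetry, and suppose that $j^{j+1}_yu\in R_{j+1}$. Then $j^ju$ is tangent to $R_j$ at $y$. Hence $j^j_y(\psi_t^*u)$ lies in $R_j$ up to $O(t^2)$. Differentiating at $t=0$ gives $j^j_y(Yu)\in R_j$.

Applying this twice shows that $G_i=Y_i^2u$ is a second order symmetry. Its symbol is $\xi_i^2\cdot\mathrm{Id}$. Now use Theorem \ref{thm:exist} with $B=0$.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Recall that a relative connection is an operator $\cD:\Gamma(\cF)\to\Omega^1(M,\mathcal E)$ that satisfies the Leibniz identity along a surjection $\cF\to\mathcal E$. An infinitesimal symmetry of $(\cF,\cD)$ is a derivation of $\cF$ whose flow, together with an induced flow on $\mathcal E$, preserves $\cD$.

If $\cD$ is formally integrable, then $R_0=\cF$ and $R_j=P^j_{\cD}(\cF)$ form a linear tower \cite[\S2.2.3]{Salazar}. A section whose $1$-jet lies in $R_1$ solves $\cD u=0$. Prolongation is natural, so the symmetries of $\cD$ are symmetries of this tower. Proposition \ref{prop:linear} applies.
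\end{proof}

If the complex characteristic cone has dimension $d$, then $d$ symmetries in general position suffice. For $d=0$ this is the case of finite type. The next example shows that $d-1$ independent symmetries do not suffice in general.

\begin{example}
On $\R^n$, $n\ge2$, consider the system
\[
(\partial_1+ix_1\partial_2)u=c\,f(x_1,x_2),\qquad dc=0,
\]
for a complex function $u$ and a real function $c$. It is formally integrable, its characteristic cone has dimension $n-1$, and $\partial_3,\dots,\partial_n$ are symmetries. The operator $\partial_1+ix_1\partial_2$ is not locally solvable at the origin \cite{Hormander}. So, for a suitable smooth $f$, no solution near the origin has $c\ne0$.
\end{example}

\subsection{Pfaffian groupoids; Corollary 2}

\begin{proof}[Proof of Corollary 2]
Let $\mathcal A$ be the Lie algebroid of $\mathcal G$, and let $a$ be a local solution of $\cD$. Since $\cD a=0$, the compatibility conditions for a Spencer operator \cite[\S5.1.1]{Salazar} reduce to
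\[
\cD_X[a,b]=\nabla_a(\cD_Xb)-\cD_{[\rho(a),X]}b .
\]
So the derivation $[a,\cdot\,]$ of $\mathcal A$ is an infinitesimal symmetry of $\cD$, with underlying vector field $\rho(a)$. By Theorem 3, the local solutions of $\cD$ span $\mathcal A$ at every point.

The flows of these solutions are local solutions of $(\mathcal G,\mathcal H)$ \cite[\S6.1.4]{Salazar}. Products and inverses of solutions are solutions, because $\mathcal H$ is multiplicative. Hence the arrows that lie on a solution form a subgroupoid, which contains a neighborhood of each unit in its source fiber. The source fibers are connected, so this subgroupoid is $\mathcal G$.
\end{proof}

\section{Lie equations}

\subsection{The integrability criterion; Theorem 4}

Let $M$ and $M'$ have the same dimension, and let $p=j^j_y\varphi$ be the jet of a local diffeomorphism from $M$ to $M'$. The map $j^j_{\varphi(y)}V\mapsto j^j_y(V\circ\varphi)$ depends only on $p$. It identifies $J^j_{\varphi(y)}TM'$ with the tangent space at $p$ to the fiber of $J^j(M,M')\to M$. So each section $a'$ of $J^jTM'$ gives a vertical vector field $a'^\sharp$ on the space of invertible jets. Its flow is left multiplication by the flow of $a'$.

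\begin{definition}
Let $A'$ be a formally transitive Lie equation on $M'$.
\begin{itemize}
\item An \textbf{almost $A'$-structure} on $M$, modelled at $x$ on $x'$, is a tower of equations $R_j\subset J^j(M,M')$ through a formal diffeomorphism $z:(M,x)\to(M',x')$, such that the tangent spaces to the fibers of $R_j\to M$ are given by $(A'_j)^\sharp$.
\item It is \textbf{integrable} if $z$ is realizable.
\item An \textbf{infinitesimal automorphism} is a germ of vector field $X$ at $x$ such that $p_*(j^jX)\in A'_j$ for all $j$ and all $p\in R_{j+1}$.
\end{itemize}
\end{definition}

In classical language, $R$ is a formally integrable almost structure for the pseudogroup of $A'$, and a solution of $R$ is an adapted chart.

\begin{proof}[Proof of Theorem 4]
Suppose first that the infinitesimal automorphisms span a non-characteristic subspace. Choose automorphisms $X_1,\dots,X_d$ and coordinates centred at $x$, such that $X_i(x)=\partial_i$ and these vectors span the subspace. Since $A'$ is transitive at $x'$, it has solutions $Z_i$ with $Z_i(x')=dz(X_i(x))$. We verify the hypotheses of Theorem \ref{thm:exist}.

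\emph{The symmetries.} Put
\[
G_i(j^2\varphi)=[Z_i,\varphi_*X_i]\circ\varphi .
\]
In coordinates this is
\[
G_i=d(d\varphi\cdot X_i)\cdot(d\varphi)^{-1}Z_i(\varphi)-dZ_i(\varphi)\cdot d\varphi\cdot X_i .
\]
Its second order part is $d^2\varphi\big(X_i,(d\varphi)^{-1}Z_i(\varphi)\big)$. So $\sigma_2(G_i)=\xi_i^2\cdot\mathrm{Id}$.

Suppose that $j_y^{j+2}\varphi\in R_{j+2}$. Then the $(j+1)$-jets of $\varphi_*X_i$ and $Z_i$ at $\varphi(y)$ lie in $A'_{j+1}$. By (L2), the $j$-jet of their bracket lies in $A'_j$. This says that $(D^\beta G_i)_{|\beta|\le j}$ is tangent to $R_j$. Thus $\ell_F(G_i)\in\cI_{j+2}$ for all $F\in\cI_j$, and $G_i$ is a second order symmetry.

\emph{The spray.} Put $B(v)=dv\cdot(d\varphi)^{-1}v$. With $V=v\circ\varphi^{-1}$ we have
\[
\exp(sV)\circ\varphi=\varphi+sv+\tfrac12s^2B(v)+O(s^3).
\]
Suppose that $j_y^{j+1}v$ is tangent to a fiber of $R_{j+1}$ at $j^{j+1}_y\varphi$. Then $j^{j+1}_{\varphi(y)}V\in A'_{j+1}$. So $j^jV$ agrees to first order at $\varphi(y)$ with a section $a'$ of $A'_j$.

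The curve $s\mapsto j^j_y(\exp(sV)\circ\varphi)$ is an integral curve of $(j^jV)^\sharp$. It therefore agrees to second order with an integral curve of $a'^\sharp$, and the latter stays in $R_j$. This is \eqref{eq:spray}.

By Theorem \ref{thm:exist}, the structure is integrable.

\emph{The converse.} Take $k$ as in (L1) for $A'$, and let $\varphi$ realize $z$ to order $k+1$. It suffices to show that $X=\varphi^*Z$ is an infinitesimal automorphism for every solution $Z$ of $A'$.

Each $p\in R_{k+1}$ near $z_{k+1}$ is obtained from a jet of $\varphi$ by flows of vector fields $a'^\sharp$ with $a'\in\Gamma(A'_{k+1})$. By (L3), $p_*(j^kX)\in A'_k$. The condition for $j<k$ follows by projection.

Now let $j>k$ and $j^{j+1}_y\psi\in R_{j+1}$. Then $j^{k+1}\psi$ lies in $R_{k+1}$ to order $j-k$ at $y$. Hence $j^k(\psi_*X)$ lies in $A'_k$ to order $j-k$ at $\psi(y)$. By (L1) this means that $j^j_{\psi(y)}(\psi_*X)\in A'_j$.
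\end{proof}

\subsection{The equivalence theorem; Theorem 2}

To apply Theorem 4 we need the standard passage from a formal isomorphism to an almost structure.

\begin{lemma}\label{lem:equiv}
Let $A$ and $A'$ be formally transitive Lie equations, and let $z$ be a formal diffeomorphism with $z_*L_x=L'_{x'}$. There is an almost $A'$-structure $R$ through $z$ such that $p_*A_j=A'_j$ for all $j$ and all $p\in R_{j+1}$.
\end{lemma}

\begin{proof}
For a section $a$ of $J^jTM$, let $a^\flat$ be the vector field on the invertible $j$-jets whose flow is right multiplication by the inverse of the flow of $a$. The fields $a^\flat$ and $a'^\sharp$, with $a\in\Gamma(A_j)$ and $a'\in\Gamma(A'_j)$, define commuting actions of the two algebroids. The orbits are immersed submanifolds whose tangent spaces are spanned by these fields. Let $R_j$ be the germ at $z_j$ of the orbit through $z_j$.

The projection $R_{j+1}\to R_j$ is a submersion, because the projections of both Lie equations are onto. The projection $R_0\to M$ is a submersion because $A_0=TM$. The identity $p_*A_j=A'_j$ holds at $p=z_{j+1}$. By (L3) it is preserved by both actions, so it holds on $R_{j+1}$.

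Let $p=j^{j+1}_y\varphi$ and let $Y$ be any vector field near $y$. Differentiating the identity $\varphi=\exp(t\varphi_*Y)\circ\varphi\circ\exp(-tY)$ gives
\begin{equation}\label{eq:chain}
d_y(j^j\varphi)(Y_y)=(j^j_yY)^\flat+(p_*j^j_yY)^\sharp .
\end{equation}
Now let $p\in R_{j+1}$, and choose $Y$ with $j^j_yY\in A_j$. The vector $Y_y$ can be arbitrary. By \eqref{eq:chain}, $j^j\varphi$ is tangent to $R_j$ at $y$. So $R$ is a tower of equations.

Finally, a tangent vector $a^\flat+a'^\sharp$ is vertical exactly when $\rho(a)=0$. In that case \eqref{eq:chain} gives $a^\flat=-(p_*a)^\sharp$, which lies in $(A'_j)^\sharp$. So the vertical tangent spaces are as required.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Let $R$ be the almost structure of Lemma \ref{lem:equiv}. Every solution of $A$ is an infinitesimal automorphism of $R$, and these solutions span $T_xM$. By Theorem 4, $z$ is realizable.

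Choose $k\ge l$ so that (L1) holds for both equations, and let $\varphi$ realize $z$ to order $k+1$. Then $\varphi_*A_k=A'_k$ near $x'$. By projection and prolongation, $\varphi_*A_j=A'_j$ for all $j$.
\end{proof}

\subsection{Analyticity; Theorem 1 and Corollary 1}

\begin{proof}[Proof of Theorem 1]
The implication $1\Rightarrow2$ is the first part of Theorem \ref{thm:classical}. The implications $2\Rightarrow3\Rightarrow4$ are immediate.

Assume 4. By (L3), the flow of a solution $X$ preserves every $A_j$. So the derivation $[X,\cdot\,]$ of $TM$ is an infinitesimal symmetry of the linear tower $A$. Proposition \ref{prop:linear} and (L1) give 2, and hence 3.

Assume 3. By Theorem \ref{thm:classical} there are an analytic Lie equation $A'$, transitive at $0\in\R^n$, and a formal diffeomorphism that carries $L_x$ onto its formal algebra. Theorem 2 gives a smooth local diffeomorphism $\varphi$ with $\varphi_*A=A'$. This $\varphi$ is the chart required in 1.
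\end{proof}

For the corollary, a \textbf{geometric structure} of order $j$ is a smooth section of a bundle associated to the bundle of $j$-th order frames of $M$. The typical fiber is an analytic manifold on which the structure group acts analytically.

\begin{proof}[Proof of Corollary 1]
Let $\Gamma$ be the pseudogroup generated by the flows of the $X_i$. Any two points are joined by an element of $\Gamma$, since $M$ is connected. Let $\mathfrak g$ be the smallest sheaf of Lie algebras of vector fields that contains the $X_i$ and is stable under $\Gamma$. Put
\[
A_{j,y}=\{j^j_yY:\ Y\in\mathfrak g_y\}.
\]
The dimension of $A_{j,y}$ does not depend on $y$, because $\Gamma$ permutes these spaces. So $A_j$ is a vector bundle with local frames of the form $j^jY_1,\dots,j^jY_b$, where $Y_1,\dots,Y_b\in\mathfrak g$. It follows that $A_j$ is a Lie subalgebroid, that $A_{j+1}\to A_j$ is onto, and that $A_{j+1}\subset J^1A_j$. Thus $A$ is a Lie equation, and the $X_i$ make it transitive at every point.

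Fix $x\in M$. By Theorem 1 there is a chart around $x$ in which $A$ is analytic. By Theorem \ref{thm:classical}, $A$ has analytic solutions $Z_1,\dots,Z_n$ that form a frame near $x$. We shrink the chart so that they form a frame on all of it.

Let $T$ be a geometric structure of order $j$ that is invariant under the $X_i$. Its infinitesimal automorphisms form a $\Gamma$-stable sheaf of Lie algebras, so they contain $\mathfrak g$. The Lie derivative $L_ZT$ at a point depends only on the $j$-jet of $Z$ there. The $j$-jet of $Z_i$ at each point is the jet of an element of $\mathfrak g$. Hence $L_{Z_i}T=0$.

Put $g_t=\exp(\sum t_iZ_i)$. For any point $y$ of the chart and small $t$,
\[
T(g_t(y))=(j^j_yg_t)\cdot T(y).
\]
The right side is analytic in $t$, and $t\mapsto g_t(y)$ is an analytic local diffeomorphism. So $T$ is analytic near $y$.
\end{proof}

\end{document}
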